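# Miller splittings of the classical groups in stable motivic homotopy theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the motivic analogue of Miller's stable splitting for general linear, unitary, symplectic and orthogonal groups, and for all their Stiefel varieties. It holds in the stable motivic homotopy category of any quasi-compact quasi-separated scheme, assuming that 2 is invertible on the base in the orthogonal case. The forms need not be split, and no prime is inverted in the coefficients. The case of $GL_n$ proves a conjecture of Gant.

## 1. Introduction

### 1.1. Previous results

Miller [Mi] proved that real, complex and quaternionic Stiefel manifolds split stably into Thom spaces over Grassmannians. The strongest motivic analogues that I know of are the following.

* Building on Williams [Wi], Gant [G1] constructed motivic spaces $X_m(m,n)$ modelling Miller's summands of $U(n)$. He proved that the motive of $GL_n$ is the sum of their motives in $\mathrm{DM}(k,\Lambda)$ when $\operatorname{char}k=0$, or when $\Lambda=\mathbb Z/\ell$ with $\ell\ne\operatorname{char}k$. He conjectured that the splitting exists in $\mathrm{SH}(k)$.
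* Peng [Pe] decomposed the Milnor–Witt motives of the varieties $GL_N/GL_{N-n}$.
* Gant [G2] obtained the splitting in $\mathrm{SH}(k)$ for the variety of 2-frames $GL_N/GL_{N-2}$.

We prove the conjecture over every base, and extend it to all Stiefel varieties of the classical types below.

### 1.2. Statements

Let $S$ be a quasi-compact quasi-separated scheme. For $Y$ smooth over $S$, put $M(Y)=\Sigma^\infty_+Y\in\mathrm{SH}(S)$. Fix one of three types.

| Type | Algebra $R$ | Forms | $d$ |
|---|---|---|---|
| O (2 invertible on $S$) | $\mathcal O_S$ | symmetric | 1 |
| U | quadratic étale over $\mathcal O_S$ | hermitian | 1 |
| Sp | $\mathcal O_S$ | alternating | 2 |

A *module* is a locally free $R$-module of constant finite rank. A *space* is a module with a nondegenerate form, and its *size* is its rank divided by $d$.

For spaces $V,U$, let $X(V,U)$ be the Stiefel scheme of isometric embeddings $V\to U$. Thus $X(V,V)$ is the isometry group. Let $\pi_m:\mathrm{Gr}_m(V)\to S$ be the smooth scheme of nondegenerate subspaces of size $m$, with tautological space $K$.

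Type U with $R=\mathcal O_S\times\mathcal O_S$ is the *linear case*. Here $V=E\times E^\vee$ for a vector bundle $E$, and $X(V,V)=GL(E)$. The scheme $\mathrm{Gr}_m(V)$ parametrizes decompositions $E=E'\oplus E''$ with $E'$ of rank $m$. It is an affine bundle over the ordinary Grassmannian.

In §4 we construct a motivic spectrum $T(V,U)$ and a *fundamental class*
$$[V,U]:T(V,U)\to M(X(V,U)),$$
both compatible with isometries and base change.

**Theorem A (duality).** *The object $T(V,U)$ is invertible and $M(X(V,U))$ is dualizable. Cap product with $[V,U]$ is an equivalence*
$$T(V,U)\otimes M(X(V,U))^\vee\simeq M(X(V,U)).$$

Let $V,W$ be spaces. Over $\mathrm{Gr}_m(V)$ we have the class $[K,K\perp W]$. Extension by the identity of $K^\perp\subset V$ maps the total space of $X(K,K\perp W)$ to $X(V,V\perp W)$. Together these give a map
$$\Phi_m:\pi_{m\sharp}T(K,K\perp W)\to M(X(V,V\perp W)),$$
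where $\pi_{m\sharp}$ is left adjoint to $\pi_m^*$. The source is the Thom spectrum of a motivic spherical fibration over $\mathrm{Gr}_m(V)$.

**Theorem B (Miller splitting).** *If $V$ has size $n$, then*
$$(\Phi_m):\ \bigoplus_{m=0}^n\pi_{m\sharp}T(K,K\perp W)\longrightarrow M(X(V,V\perp W))$$
*is an equivalence in $\mathrm{SH}(S)$.*

**Theorem C (Gant's conjecture).** *Over any $S$, in particular over $\mathbb Z$ and over every field, Gant's cofibre sequences $X_m(m,n)\to X_m(n)\to X_{m+1}(n)$ split in $\mathrm{SH}(S)$, and*
$$\Sigma^\infty GL_n\simeq\bigoplus_{m=1}^n\Sigma^\infty X_m(m,n).$$

The spheres $T(V,U)$ are described explicitly in §8.

### 1.3. Method

We write $M(X(V,U))$ as an exponential integral, using a Lagrange multiplier $B$ for the equation defining $X(V,U)$. The rank of $B$ gives a filtration, and the open stratum gives the fundamental class. We identify the layers of this filtration and split it using duality.

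Several ideas are borrowed. Inducing a top cell over Grassmannians follows Miller and Crabb [Mi, Cr]. Using a tower opposite to Miller's filtration is familiar from Weiss calculus [Ar]. The exponential kernel is a translate of Laumon's [La]; see [GP, Kh] for motivic versions. Propositions 4.3 and 6.2 are modelled on Gindikin's product formula for gamma functions of cones and on Gyoja's Fourier transform theorem [Gy]. Invertibility of reduced motives of affine quadrics over perfect fields, with the characteristic inverted, is due to Bachmann [Ba]. We adapt the idea of treating isotropic and anisotropic cases separately.

## 2. Conventions

We use the six operations on $\mathrm{SH}$ [Ay, CD, Ho]: base change, projection formulas, localization, homotopy invariance and purity, with their usual compatibilities. Evident pullbacks are omitted from the notation. Put $D=\underline{\mathrm{Hom}}(-,\mathbf 1)$; this commutes with smooth pullback.

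For $y:Y\to S$ write $\int_YF=y_!F$. If $y$ is smooth, let $\omega_Y$ be the Thom spectrum of its tangent bundle. Then $y_\sharp F\simeq\int_Y\omega_Y\otimes F$, and $M(Y)\simeq y_!y^!\mathbf 1$ naturally in $Y$. We record two further standard facts.

**(F1)** If $y$ is smooth and proper, then $y_\sharp$ preserves dualizable objects. Moreover, for every $F$, the map $y_\sharp DF\to Dy_*F$ adjoint to the dual of the counit $y^*y_*F\to F$ is an equivalence. Under $y_\sharp\simeq y_*(\omega_Y\otimes-)$, this map is the Verdier equivalence $y_*\underline{\mathrm{Hom}}(F,y^!\mathbf 1)\simeq Dy_!F$.

**(F2)** On a Noetherian scheme of finite dimension, a motivic spectrum vanishes if its pullbacks to all residue fields vanish [BH, Prop. B.3].

Our theorems are Zariski local and stable under base change. Locally the data descend to a finitely generated ring. We therefore assume in the proofs that $S$ is of finite type over $\mathbb Z$.

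## 3. Exponential integrals

Let $j:\mathbb A^1\smallsetminus\{1\}\to\mathbb A^1$ be the inclusion, and put $\kappa=j_*\mathbf 1\in\mathrm{SH}(\mathbb A^1_{\mathbb Z})$. For a function $f$ on a scheme $Y$, define
$$e^f=f^*\kappa\in\mathrm{SH}(Y).$$
Then $e^0=\mathbf 1$. The notation is only a mnemonic: we do not identify $e^{f+g}$ with $e^f\otimes e^g$.

Let $a$ be a vector bundle projection and $i$ a section. Then
$$a_!i_*i^!a^*E\to a_!a^*E\quad\text{is an equivalence for every }E.\tag{3.1}$$
Indeed, replace $a^*$ by its twist $a^!$. The counit $a_!a^!E\to E$ is an equivalence by homotopy invariance, and its composite with our map is the identity. For $a:\mathbb A^1_S\to S$, localization and base change now give
$$a_!j_*j^*a^*E=0,\qquad a_!\kappa=0.\tag{3.2}$$

**Lemma 3.1.** *Let $s$ be a section of a vector bundle $N$ on $Y$, with zero scheme $i:Z\to Y$. Let $g$ be a function on $Y$, and let $\rho:N^\vee\to Y$ have fibre coordinate $B$. Restriction to $\rho^{-1}Z$ gives an equivalence*
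$$\rho_!e^{\langle B,s\rangle+g}\simeq i_*\big(\mathrm{Th}(-N^\vee)\otimes e^g\big).$$

*Proof.* Locally on $Y\smallsetminus Z$, the exponent is one of a system of affine coordinates on the fibres of $\rho$. The left side therefore vanishes there by (3.2). Over $Z$ the exponent is $g$, and homotopy invariance applies. ∎

Let $N$ be a vector bundle on $S$. Apply the lemma to the tautological section over $Y=N$. Restriction to $B=0$ gives a map $0_*\mathrm{Th}(-N^\vee)\to\mathbf 1_N$, and hence
$$\alpha_N:\mathrm{Th}(-N^\vee)\to0^!\mathbf 1_N=\mathrm{Th}(-N).$$
This is an equivalence. Indeed, by (3.1) its fibre is $\int_{N\times(N^\vee\smallsetminus0)}e^{\langle B,s\rangle}$, which vanishes by Lemma 3.1 on integrating first over $N$.

Now let $H$ be smooth over $S$. Call $s:H\to N$ *transverse* if it is smooth along its zero scheme $Z$. Lemma 3.1, the map $\alpha_N$ and the tangent sequence of $Z\subset H$ then give
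$$\delta_s:\int_{H\times N^\vee}\omega_H\otimes e^{\langle B,s\rangle}\ \simeq\ \int_Z\omega_H\otimes\mathrm{Th}(-N)\ \simeq\ M(Z).$$
This equivalence is compatible with base change.

**Lemma 3.2.** *Let $N\to N_1$ be a quotient bundle. Suppose that $s$ and its image $s_1$ are transverse, with zero schemes $Z\subset Z_1$.*

*(a) Under $\delta_s$ and $\delta_{s_1}$, restriction to $N_1^\vee\subset N^\vee$ is the natural map $M(Z)\to M(Z_1)$.*

*(b) Suppose that $N=N_1\oplus N_2$, that $Z_1\to P\xrightarrow{p}S$ are smooth maps, and that $s_2|_{Z_1}$ is transverse relative to $P$. Up to an automorphism of $\mathbf 1_S$, the map $\delta_s$ is obtained by first integrating over $N_1^\vee$, which gives $\int_{Z_1\times N_2^\vee}\omega_{Z_1}\otimes e^{\langle B_2,s_2\rangle}$, and then applying $p_\sharp$ of the relative equivalence $\delta_{s_2}$.*

*Proof.* (a) Let $i:Z\to H$ and $i_1:Z_1\to H$ be the inclusions. By the definition of $\alpha_N$ and smooth base change near $Z$, restriction to $B=0$ is the counit
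$$\rho_!e^{\langle B,s\rangle}\simeq i_*i^!\mathbf 1\to\mathbf 1_H.$$
The same holds for $s_1$. Restriction to $N_1^\vee$ is thus a map $i_*i^!\mathbf 1\to i_{1*}i_1^!\mathbf 1$ over $\mathbf 1_H$. By adjunction there is only one such map. Apply $\int_H\omega_H\otimes-$.

(b) Both procedures restrict to $Z\times N^\vee$, integrate over $N^\vee$, and identify $\omega_H\otimes\mathrm{Th}(-N^\vee)$ with $\omega_Z$. One uses $\alpha_N$ and the other $\alpha_{N_1}\otimes\alpha_{N_2}$; these differ by an automorphism of $\mathbf 1_S$. The remaining identifications come from the tangent sequences of $Z\subset Z_1\subset H$ and of the maps to $P$. They agree by associativity of the Thom equivalences of exact sequences. ∎

**Lemma 3.3.** *Suppose $\mathbb G_m$ acts on an $S$-scheme $Y'$, and $g$ is a function with $g(uy)=ug(y)$. For every function $f$ on an $S$-scheme $Y$,*
$$(Y\times_SY'\to Y)_!\,e^{f+g}\simeq e^f\otimes\int_{Y'}e^g.$$

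*Proof.* By base change we may take $Y=\mathbb A^1_S$, with $f=t$ the coordinate. Put $E=\int_{Y'}e^g$. By (3.2), $a_!$ kills both sides.

Dilations centred at $1$ preserve $\kappa$, also in families by smooth base change. Hence $e^{t+(1-t)g}\simeq e^g$ where $1-t$ is invertible. The substitution $y\mapsto(1-t)y$ now shows that the left side restricts to $j^*a^*E$ away from $1$. So does the right side.

Any $F$ with these two properties is equivalent to $j_*j^*a^*E$. Indeed, the cone of $F\to j_*j^*F$ is supported on the section $1$, and is killed by $a_!$ by (3.2), so it is zero. ∎

## 4. The fundamental class

For a module $V$, let $\mathrm{Form}(V)$ be the vector bundle on $S$ of forms of the given type, and let $\mathcal B(V)$ be its dual. Write $\dagger$ for conjugate transpose. Put $\epsilon=-1$ in type Sp and $\epsilon=1$ otherwise.

In a basis, $\mathcal B(V)$ consists of symmetric, hermitian or alternating matrices. The pairing $\langle B,c\rangle$ is $\operatorname{tr}(Bc)$ in types O and U, and $\sum_{i<j}B_{ij}c_{ij}$ in type Sp. A linear map $g$ acts by $g^*c=g^\dagger cg$ and $g_*B=gBg^\dagger$. Let $\mathcal B^\times(V)$ be the open set of invertible $B$.

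Fix a space $(U,h)$ and put $H(V)=\mathrm{Hom}_R(V,U)$. Let $V$ carry a form $c$, **possibly degenerate**. For locally closed $Z\subset\mathcal B(V)$, define
$$f(A,B)=\langle B,A^*h-c\rangle,\qquad I_V(Z)=\int_{H(V)\times Z}\mathrm{Th}(H(V))\otimes e^f,$$
$$T(V,U)=I_V(\mathcal B^\times(V)).$$
The construction $I_V$ is covariant for open immersions and contravariant for closed immersions.

If $K\subset V$ is a subbundle with the restricted form, then $H(V)\to H(K)$ is an affine bundle. Homotopy invariance gives
$$I_V(Z)\simeq I_K(Z)\qquad\text{for }Z\subset\mathcal B(K)\subset\mathcal B(V).\tag{4.1}$$

The map $A\mapsto A^*h$ is smooth at every split injection $A$. Its derivative is $\dot A\mapsto b+\epsilon b^\dagger$, where $b=A^\dagger h\dot A$ is an arbitrary matrix. This is surjective in each type: in type O because 2 is invertible, and in type U because the trace of $R$ is surjective.

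If $c$ is nondegenerate, it follows that $s(A)=A^*h-c$ is transverse. Its zero scheme is $X(V,U)$. We define
$$[V,U]:T(V,U)\to I_V(\mathcal B(V))\overset{\delta_s}{\simeq}M(X(V,U)).$$
Lemma 3.2(a) and (4.1) give the following.

**Lemma 4.1.** *For spaces $K\subset V$, restriction to $\mathcal B(K)\subset\mathcal B(V)$ corresponds to the map $M(X(V,U))\to M(X(K,U))$ induced by $A\mapsto A|_K$.* ∎

The next lemma will be used twice.

**Lemma 4.2.** *Let $(V,c)=(V_1,c_1)\perp(V_2,c_2)$ with $c_1$ nondegenerate. Let*
$$\beta:H(V)\times\mathcal B^\times(V)\to\mathcal B(V_2)$$
*send $(A,B)$ to the lower right block $B_2$ of $B$. Then $\beta_!e^f$ vanishes on the complement of $\mathcal B^\times(V_2)$.*

*Proof.* By (F2) we may work over a field and fix a singular $B_2$. Let $Y$ be the fibre of $\beta$ over it. Choose a unimodular column $\lambda$, supported in the $V_2$-coordinates, with $B_2\lambda=0$. This is possible for split $R$ too, since the two components of $B_2$ are transposes of each other.

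For $(A,B)\in Y$, the vector $w=B\lambda$ is unimodular and lies in $V_1$. For $x\in V_1$ put $g_x=1+x\lambda^\dagger$. Since $\lambda^\dagger w=0$,
$$g_xBg_x^\dagger=B+wx^\dagger+\epsilon xw^\dagger.$$
Hence $x\cdot(A,B)=(Ag_x^{-1},g_xBg_x^\dagger)$ defines an action of the vector group $V_1$ on $Y$, and
$$f(x\cdot(A,B))=f(A,B)-\ell_B(x).$$
Here $\ell_B(x)$ is $2c_1(w,x)$, $\operatorname{Tr}c_1(w,x)$ or $c_1(w,x)$, in types O, U and Sp respectively. This linear form is nonzero at every point of $Y$.

By Lemma 3.1, $\int_{V_1\times Y}e^{f(x\cdot y)}=0$. The substitution $(x,y)\mapsto(x,x\cdot y)$ identifies this integral with $\mathrm{Th}(-V_1)\otimes\int_Ye^f$. ∎

Now let $V=K\perp L$ be an orthogonal sum of spaces. Abbreviate $X_V=X(V,U)$ and $X_K=X(K,U)$, with projections
$$X_V\xrightarrow{q}X_K\xrightarrow{p}S.$$
Over $X_K$, let $U_1$ be the orthogonal complement of the universal embedding. Then $X_V=X(L,U_1)$ as an $X_K$-scheme. Write $K^-$ for $K$ with its form negated, and put
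$$T'=\mathrm{Th}(-\mathrm{Hom}_R(L,K))\otimes T(L,U\perp K^-)\in\mathrm{SH}(S).$$

**Proposition 4.3.** *There are equivalences $p^*T'\simeq T(L,U_1)$ and $T(V,U)\simeq T'\otimes T(K,U)$ under which $[V,U]$ is the composite*
$$T'\otimes T(K,U)\xrightarrow{1\otimes[K,U]}T'\otimes M(X_K)=p_\sharp p^*T'\xrightarrow{p_\sharp[L,U_1]}p_\sharp q_\sharp\mathbf 1=M(X_V).$$

*Proof.* Let $\Omega\subset\mathcal B(V)$ be the open set where the $L$-block $B_2$ is invertible, and put $\Omega^\times=\Omega\cap\mathcal B^\times(V)$. By Lemma 4.2, $I_V(\Omega^\times)\to T(V,U)$ is an equivalence. So $[V,U]$ is the composite
$$I_V(\Omega^\times)\to I_V(\Omega)\to I_V(\mathcal B(V)).\tag{4.2}$$
Let $\mathcal A(Z)$ be the $!$-pushforward of $\mathrm{Th}(H(V))\otimes e^f$ from $H(V)\times Z$ to $H(K)$, so that $I_V(Z)=\int_{H(K)}\mathcal A(Z)$. Let $i:X_K\to H(K)$ be the inclusion. We compute $\mathcal A(\Omega)$ in two ways.

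*First computation.* Taking Schur complements, every $B\in\Omega$ is uniquely of the form
$$B=B_1+\gamma_*B_2,\qquad B_1\in\mathcal B(K),\quad\gamma=(x,1):L\to K\oplus L.$$
Moreover $B$ is invertible exactly when $B_1$ is. In the coordinates $A_1=A|_K$ and $A'=A\gamma$,
$$f=\langle B_1,A_1^*h-c_K\rangle+\langle B_2,A'^*h-x^*c_K-c_L\rangle.$$
Thus $H(V)\times\Omega$ is the product of $H(K)\times\mathcal B(K)$ and $\mathrm{Hom}_R(L,U\perp K^-)\times\mathcal B^\times(L)$. The function $f$ is the sum of the functions attached to $(K,U)$ and $(L,U\perp K^-)$.

The second function has weight one for scaling $B_2$. Lemmas 3.3 and 3.1 therefore give
$$\mathcal A(\Omega)\simeq i_*(\omega_{X_K}\otimes p^*T').$$
The equivalence of Lemma 3.3 already holds on $H(K)\times\mathcal B(K)$, so it identifies the first arrow of (4.2) with $1\otimes[K,U]$.

*Second computation.* Write $\mathrm{Form}(V)=N_1\oplus\mathrm{Form}(L)$, where $N_1$ consists of the forms vanishing on $L$. Then $\Omega=N_1^\vee\times\mathcal B^\times(L)$.

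The equation $s_1=0$ says that $A|_K$ is isometric and that $A(L)\perp A(K)$. It is transverse, and its zero scheme is the vector bundle $\mathrm{Hom}_R(L,U_1)$ over $X_K$. Integrating over $N_1^\vee$ by Lemma 3.1 gives
$$\mathcal A(\Omega)\simeq i_*(\omega_{X_K}\otimes T(L,U_1)).$$
By Lemma 3.2(b), the second arrow of (4.2) becomes $p_\sharp[L,U_1]$, up to an automorphism of $\mathbf 1_S$.

Since $i_*$ is fully faithful, comparing the two computations gives $p^*T'\simeq T(L,U_1)$. We absorb the automorphism of $\mathbf 1_S$ into the equivalence $T(V,U)\simeq T'\otimes T(K,U)$. ∎

## 5. Duality

Let $p:X\to S$ be smooth and $\varphi:T\to M(X)$ a map. For $F\in\mathrm{SH}(X)$, define
$$\mathrm{cap}_\varphi(F):T\otimes p_*F\to p_\sharp\mathbf 1\otimes p_*F\simeq p_\sharp p^*p_*F\to p_\sharp F.$$
For $F=\mathbf 1$ we write simply $\mathrm{cap}_\varphi:T\otimes DM(X)\to M(X)$. This map is obtained by contracting one factor of $\Delta\varphi:T\to M(X)\otimes M(X)$.

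For smooth $y:Y\to S$, let $J_Y$ be the thick subcategory generated by $y_!\mathrm{SH}(Y)$. It is a tensor ideal by the projection formula.

**Lemma 5.1.** *A dualizable object $C\in J_Y$ with $y^*C=0$ is zero. A dualizable object $E$ is invertible if it becomes invertible both in $\mathrm{SH}(Y)$ and in $\mathrm{SH}(S)/J_Y$.*

*Proof.* The projection formula gives $C\otimes J_Y=0$, so $C\otimes C=0$. But $C$ is a retract of $C\otimes DC\otimes C$. For the second statement, take $C$ to be the cone of $E\otimes DE\to\mathbf 1$. ∎

**Lemma 5.2.** *Let $\psi$ be a quadratic form with perfect polar form $b$ on a vector bundle $E$. Put $X=\{\psi=1\}$ and $T_\psi=\mathrm{fib}(M(X)\to\mathbf 1)$. Then $M(X)$ is dualizable, $T_\psi$ is invertible, and cap product with $T_\psi\to M(X)$ is an equivalence.*

*Proof.* The scheme $X$ is the complement of the smooth divisor $P=\{\psi=0\}\subset\mathbb P(E)$ in the smooth projective quadric $\{\psi=z^2\}$. Purity and (F1) show that $M(X)$ is dualizable.

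We prove invertibility over all bases by induction on the rank of $E$. In rank zero, $T_\psi=\mathbf 1[-1]$. In any rank, $T_\psi\simeq\mathbf 1[-1]$ modulo $J_X$. By Lemma 5.1 we may therefore pull back to $X$, and assume that $X$ has a section $v_0$. We now apply Lemma 5.1 with $Y=P$.

Over $P$, we can write Zariski locally $\psi=xy\perp\psi'$. Lemma 3.2(a), with $N_1=0$, gives
$$T_\psi\simeq\int_{E\times\mathbb G_m}\mathrm{Th}(E)\otimes e^{t(\psi-1)}.$$
Integrating over $x$ yields
$$T_\psi\simeq S^{2,1}\otimes T_{\psi'},\tag{5.1}$$
which is invertible by induction.

It remains to work modulo $J_P$. An open immersion of smooth schemes whose complement maps to $P$ induces an equivalence on $M$ modulo $J_P$, by localization. Consider
$$X\smallsetminus v_0\to\mathbb P(E),\qquad v\mapsto[v-v_0].$$
It identifies the preimage of $\mathbb P(E)\smallsetminus P$ with $\mathbb A\smallsetminus P$, where $\mathbb A=\{[w]:b(v_0,w)\ne0\}$ is an affine bundle over $S$. The inverse is $[w]\mapsto v_0-b(v_0,w)\psi(w)^{-1}w$.

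Hence $M(X\smallsetminus v_0)\to\mathbf 1$ is an equivalence modulo $J_P$. So $T_\psi$ becomes $M(X)/M(X\smallsetminus v_0)$, which is invertible by purity. This proves invertibility.

Finally, the cone of the cap product is dualizable. It lies in $J_X$, because $DM(X)$ is a retract of $DM(X)\otimes M(X)\otimes DM(X)$. By Lemma 5.1 we may again assume that $X$ has a section, so that $M(X)=\mathbf 1\oplus T_\psi$. The cap product is then a map
$$T_\psi\oplus(T_\psi\otimes DT_\psi)\to T_\psi\oplus\mathbf 1.$$
By the counit identities for $\Delta$, its diagonal entries are the identity and the evaluation, and its entry $T_\psi\to\mathbf 1$ is zero. It is therefore an equivalence. ∎

**Proof of Theorem A.** Size zero is trivial. If $V$ has size one, then $c$ trivializes the line bundle $\mathrm{Form}(V)$. We have $A^*h=\psi(A)c$ for a quadratic form $\psi$ on $H(V)$ with perfect polar form. By Lemma 3.2(a), $[V,U]$ is the map $T_\psi\to M(X)$, so Lemma 5.2 applies.

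In the situation of Proposition 4.3, the projection formula shows that $\mathrm{cap}_{[V,U]}$ is the composite
$$T'\otimes T(K,U)\otimes p_*q_*\mathbf 1\xrightarrow{1\otimes\mathrm{cap}_{[K,U]}(q_*\mathbf 1)}p_\sharp(p^*T'\otimes q_*\mathbf 1)\xrightarrow{p_\sharp\mathrm{cap}_{[L,U_1]}}p_\sharp q_\sharp\mathbf 1.\tag{5.2}$$

We induct on the size of $V$. Zariski locally, $V=K\perp L$ with $L$ of size one. Then $T'$ is invertible, and hence so is $T(V,U)$. The cofibre sequence
$$p^*T'\to q_\sharp\mathbf 1\to\mathbf 1$$
shows that $M(X_V)$ is dualizable. It also shows that $q_*\mathbf 1=Dq_\sharp\mathbf 1$ is an extension of two objects pulled back from $S$.

Since $M(X_K)$ is dualizable, $\mathrm{cap}_{[K,U]}(p^*E)=\mathrm{cap}_{[K,U]}\otimes E$ for all $E$, and this is an equivalence by induction. So the first arrow of (5.2) is an equivalence. The second is an equivalence by the size one case over $X_K$. ∎

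## 6. Degenerate subspaces do not contribute

We need the contraction lemma, which goes back to Springer [Sp]. We include a proof in the form required.

**Lemma 6.1.** *Let $\nu:N\to S$ be a vector bundle, and define $\sigma:\mathbb A^1\times N\to N$ by $\sigma(t,x)=t^2x$. If $\sigma^*F\simeq\mathrm{pr}^*F$ over $\mathbb G_m\times N$, then $\nu_*F\simeq0^*F$.*

*Proof.* By localization it suffices to show that $\nu_*F=0$ when $0^*F=0$. In that case $\sigma^*F$ is extended by zero from $\mathbb G_m\times N$. The given equivalence thus extends to a map $\theta:\sigma^*F\to\mathrm{pr}^*F$.

For any $u:\nu^*E\to F$, consider $\theta\circ\sigma^*u:\mathrm{pr}^*\nu^*E\to\mathrm{pr}^*F$. Its restrictions to $t=0$ and $t=1$ agree, because $\mathrm{pr}^*$ is fully faithful. The first is zero, and the second is $u$ followed by an automorphism. Hence $u=0$. ∎

Let $V$ be a space and put $G=\mathrm{Gr}_m(V)$. This is open in the smooth proper scheme $\bar\pi:\bar G\to S$ of all $R$-subbundles of $V$ of rank $dm$. Give the tautological module $K$ on $\bar G$ the restricted form, and put
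$$\mathcal F=T(K,U)\in\mathrm{SH}(\bar G).$$

**Proposition 6.2.** *The restriction of $D\mathcal F$ to $\bar G\smallsetminus G$ is zero.*

*Proof.* Put $K_0=R^{dm}$. On $\mathrm{Form}(K_0)$, let $\mathcal F_0=T(K_0,U)$, formed with the universal form. The scheme of split injections $K_0\to V$ maps smoothly to $\bar G$, surjectively on field-valued points. It also maps smoothly to $\mathrm{Form}(K_0)$, by the derivative computation in §4. The pullbacks of $\mathcal F$ and $\mathcal F_0$ to it agree. By (F2), it suffices to show that $D\mathcal F_0$ vanishes at every field-valued form of rank $dr$ with $r<m$.

Write $K_0=K_1\oplus K_2$ with $K_1=R^{dr}$, so that $K_2\neq0$. Let $S'$ be the scheme of pairs $(g,c_1)$, where $g\in\mathrm{Aut}_R(K_0)$ and $c_1$ is a nondegenerate form on $K_1$. Consider the vector bundle $\nu:N=S'\times\mathrm{Form}(K_2)\to S'$ and the map
$$N\to\mathrm{Form}(K_0),\qquad(g,c_1,c_2)\mapsto g^*(c_1\perp c_2).$$
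This map is smooth. At $g=1$, varying $c_1$ and $c_2$ gives the diagonal blocks, and varying $g$ in $\mathrm{Hom}_R(K_2,K_1)$ gives the off-diagonal block. Equivariance handles general $g$. Every form of rank $dr$ over a field lifts to the zero section of $N$, by splitting off its radical.

The pullback of $\mathcal F_0$ to $N$ is $\mathcal E=T((K_0,c_1\perp c_2),U)$. We must show that $0^*D\mathcal E=0$.

Scaling $K_2$ by a unit $t$ is an isometry from $c_1\perp t^2c_2$ to $c_1\perp c_2$. So $\mathcal E$ satisfies the hypothesis of Lemma 6.1. So does $D\mathcal E$, since $\sigma$ is smooth on $\mathbb G_m\times N$. Therefore
$$0^*D\mathcal E\simeq\nu_*D\mathcal E\simeq D\nu_\sharp\mathcal E.$$

Up to a Thom twist, $\nu_\sharp\mathcal E$ is the integral of $e^f$ over the triples $(A,B,c_2)$ with $B$ invertible. The variable $c_2$ enters $f$ only through $-\langle B_2,c_2\rangle$. By Lemma 3.1, integrating over $c_2$ leaves a twist of the integral over the pairs $(A,B)$ with $B$ invertible and $B_2=0$. This vanishes by Lemma 4.2, applied to $c_1\perp0$. ∎

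## 7. Proof of Theorem B

Put $U=V\perp W$.

**Step 1: the rank filtration.** Let $\mathcal B_{\le m}\subset\mathcal B(V)$ be the closed locus where $B$ has rank at most $dm$, and put $\mathcal B_m=\mathcal B_{\le m}\smallsetminus\mathcal B_{\le m-1}$. Put $P_m=I_V(\mathcal B_{\le m})$ and $Q_m=I_V(\mathcal B_m)$. Then $P_{-1}=0$ and $P_n=M(X_V)$. Dualizing the localization sequences gives cofibre sequences
$$DP_{m-1}\to DP_m\to DQ_m.\tag{7.1}$$

**Step 2: the layers.** Use the notation of §6, with $\pi=\pi_m$. Sending $B$ to its image identifies $\mathcal B_m$ with the total space of $\mathcal B^\times(K)$ over $\bar G$. By (4.1), $Q_m\simeq\bar\pi_*\mathcal F$.

Now work over $G$. The bundle $\mathcal B(K)$ is closed in $G\times\mathcal B_{\le m}$, and it meets $G\times\mathcal B_m$ in $\mathcal B^\times(K)$. Restriction gives a commutative square in $\mathrm{SH}(G)$:
$$\begin{array}{ccc}\pi^*Q_m&\longrightarrow&\pi^*P_m\\ {\scriptstyle u}\big\downarrow&&\big\downarrow{\scriptstyle r}\\ T(K,U)&\xrightarrow{[K,U]}&M(X_K).\end{array}\tag{7.2}$$
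The subscheme $\mathcal B^\times(K)$ is the preimage of the diagonal $G\subset G\times\bar G$. So $u$ is the restriction to $G$ of the counit $\bar\pi^*\bar\pi_*\mathcal F\to\mathcal F$.

By Proposition 6.2, $D\mathcal F$ is extended by zero from $G$. Together with (F1), this shows that the adjoint of $Du$ is an equivalence
$$\pi_\sharp T(K,U)^{-1}\simeq\bar\pi_\sharp D\mathcal F\simeq DQ_m.\tag{7.3}$$

**Step 3: splitting the filtration.** The inclusion $K\subset U$ is a section $\iota$ of $p:X_K\to G$. By Theorem A it has a Poincaré dual class
$$\eta:T(K,U)^{-1}\to DM(X_K),$$
characterized by $\mathrm{cap}_{[K,U]}\circ(1\otimes\eta)=M(\iota)$.

The pairing of $\eta$ with $[K,U]$ is the composite of $M(\iota)$ with $M(X_K)\to\mathbf 1$, which is the identity. In other words, $D[K,U]\circ\eta=\mathrm{id}$.

Let $\theta_m:\pi_\sharp T(K,U)^{-1}\to DP_m$ be adjoint to $Dr\circ\eta$. By (7.2), its composite with $DP_m\to DQ_m$ is the equivalence (7.3). So $\theta_m$ splits (7.1). Let $\Theta_m$ be the composite of $\theta_m$ with $DP_m\to DP_n$. Induction along the filtration gives an equivalence
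$$(\Theta_m):\bigoplus_{m=0}^n\pi_{m\sharp}T(K,U)^{-1}\xrightarrow{\ \simeq\ }DM(X_V).\tag{7.4}$$
By Lemma 4.1, $\Theta_m$ is adjoint to $DM(q)\circ\eta$, where $q:G\times X_V\to X_K$ is restriction to $K$.

**Step 4: identifying the maps.** Tensor (7.4) with $T(V,U)$ and compose with $\mathrm{cap}_{[V,U]}$. By Theorem A, the result is an equivalence onto $M(X_V)$. We show that its $m$-th component is $\Phi_{n-m}$, up to an equivalence of the source.

Over $G$, write $V=K\perp L$ and apply Proposition 4.3. Since $\iota^*U_1=L\perp W$, we obtain
$$T(V,U)\otimes T(K,U)^{-1}\simeq T'\simeq T(L,L\perp W).$$
The map $DM(q)$ is $p_*$ applied to the unit $\mathbf 1\to q_*\mathbf 1$. By (5.2) and the naturality of $\mathrm{cap}_{[K,U]}(F)$ in $F$, the map $\mathrm{cap}_{[V,U]}\circ(1\otimes DM(q)\eta)$ is
$$T'\xrightarrow{1\otimes M(\iota)}p_\sharp p^*T'\xrightarrow{p_\sharp[L,U_1]}p_\sharp q_\sharp\mathbf 1.\tag{7.5}$$

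Applying $\iota^*$ to the unit $F\to p^*p_\sharp F$ gives a natural transformation $\iota^*F\to p_\sharp F$. For $F=p^*T'$ it is the first arrow of (7.5). For $F=q_\sharp\mathbf 1$ it is induced by the inclusion of the fibre of $q$ over $\iota$. By naturality, (7.5) is $\iota^*[L,U_1]=[L,L\perp W]$ followed by this inclusion.

The fibre is $X(L,L\perp W)$, embedded by $A\mapsto\mathrm{id}_K\perp A$. Under the isomorphism $\mathrm{Gr}_m(V)\cong\mathrm{Gr}_{n-m}(V)$ given by $K\mapsto L$, the adjoint of (7.5) is therefore $\Phi_{n-m}$. ∎

## 8. Gant's conjecture and the summands

### 8.1. Proof of Theorem C

The argument works in every type. Fix $W$, and let $V$ have size $n$. For $I=\{i_1<\dots<i_r\}\subset\{0,\dots,n\}$, let $A_I(V)$ be the scheme of chains
$$K_{i_1}\subset\dots\subset K_{i_r}\subset V$$
of nondegenerate subspaces of the indicated sizes, together with a point of $X(K_{i_1},K_{i_1}\perp W)$. Put $A_\varnothing(V)=X(V,V\perp W)$.

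Forgetting subspaces, and extending the embedding by the identity when necessary, makes these schemes a strictly commutative cube. Let $C_m(V)$ be the total cofibre of the subcube $M(A_I(V))$ with $I\subset\{0,\dots,m-1\}$. Separating the subsets that contain $m$ gives cofibre sequences
$$\pi_{m\sharp}C_m(K)\to C_m(V)\to C_{m+1}(V).\tag{8.1}$$

In the linear case with $E=\mathcal O^n$ and $W=0$, the scheme $A_I(V)$ is Gant's $A(i_1,\dots,i_r,n)$, with the same structure maps [G1, §3]. His spaces are the iterated cofibres of these cubes [G1, §6]. So for $m\ge1$,
$$C_m(V)=\Sigma^\infty X_m(n),\qquad\pi_{m\sharp}C_m(K)=\Sigma^\infty X_m(m,n),$$
and (8.1) is the stabilization of his cofibre sequence. Here $X_n(n,n)=X_n(n)$ and $X_{n+1}(n)=*$.

Put $E_j(V)=\pi_{j\sharp}T(K,K\perp W)$. We claim that for all $S$ and all $V$ of size $n\ge m$, the composite
$$\bigoplus_{j=m}^nE_j(V)\xrightarrow{(\Phi_j)}C_0(V)\to C_m(V)\tag{8.2}$$
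is an equivalence. For $m=0$ this is Theorem B.

Assume the claim for $m$. Applied to the tautological space over $\mathrm{Gr}_m(V)$, it shows that $T(K,K\perp W)\to C_0(K)\to C_m(K)$ is an equivalence. Thus $E_m(V)\simeq\pi_{m\sharp}C_m(K)$. The square
$$\begin{array}{ccc}\pi_{m\sharp}C_0(K)&\to&\pi_{m\sharp}C_m(K)\\ \downarrow&&\downarrow\\ C_0(V)&\to&C_m(V)\end{array}$$
commutes, and $\Phi_m$ is by definition the fundamental class followed by its left arrow. So (8.2) identifies the first map of (8.1) with the inclusion of the summand $E_m(V)$. Hence (8.1) splits, and the claim follows for $m+1$.

Since $X_1(n)$ is $GL_n$ pointed at the identity, the case $m=1$ of (8.2) completes the proof. ∎

### 8.2. The spheres

Restricting Proposition 4.3 to the inclusion $K\subset U$ gives
$$T(K\perp L,\,K\perp L\perp W)\simeq T(K,\,K\perp L\perp W)\otimes T(L,\,L\perp W).$$
So $T(V,V\perp W)$ is Zariski locally a tensor product of reduced suspension spectra of affine quadrics. In the linear and symplectic cases the corresponding quadratic forms are locally hyperbolic. If $V$ has size $m$ and $W$ has size $w$, then (5.1) gives, Zariski locally,
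$$T(V,V\perp W)\simeq\bigotimes_{i=w+1}^{w+m}S^{2i-1,i}\quad\text{(linear)},\qquad T(V,V\perp W)\simeq\bigotimes_{i=w+1}^{w+m}S^{4i-1,2i}\quad\text{(Sp)}.$$

In the linear case let $V=E\times E^\vee$ and $W=F\times F^\vee$, and write $S^{\mathrm{ad}E}=T(V,V)$. This object is locally $S^{m^2,\,m(m+1)/2}$. The contribution of $W$ to $f$ is $\operatorname{tr}(Bba)$, with $a:E\to F$ and $b:F\to E$. Since $B$ is invertible, integrating over $b$ by Lemma 3.1 gives, globally,
$$T(V,V\perp W)\simeq S^{\mathrm{ad}E}\otimes\mathrm{Th}(\mathrm{Hom}(E,F)).$$

Let $g_m:\mathrm{Gr}(m,n)\to S$ be the ordinary Grassmannian, with tautological bundle $\gamma_m$. By homotopy invariance, Theorem B takes the form of Miller's original formula:
$$\Sigma^\infty_+(GL_N/GL_{N-n})\simeq\bigoplus_{m=0}^ng_{m\sharp}\Big(S^{\mathrm{ad}\gamma_m}\otimes\mathrm{Th}\big(\mathrm{Hom}(\gamma_m,\mathcal O^{N-n})\big)\Big).$$
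The summand $m=1$ is $\Sigma^{1,1}\Sigma^\infty(\mathbb P^{N-1}/\mathbb P^{N-n-1})$. For $n=2$ the top summand is $S^{4N-4,2N-1}$, which recovers the decomposition in [G2].
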